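\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ev}{\mathsf{e}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

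\title[Strong approximation of structured populations]{Strong Gaussian approximation of multi-type general branching processes with population dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a multi-type population, of size comparable to a carrying capacity $K$, whose birth and death rates depend on age, type and population composition. The Central Limit Theorem of Fan, Hamza, Jagers and Klebaner for this model holds in the Sobolev space $W^{-4}$, requires four derivatives of the rates in age, and gives no speed of convergence. We show that, with a suitable centring, it holds in $W^{-\alpha}$ for every $\alpha>1/2$, which is the optimal range, for rates that are merely measurable in age. For litters with exponential tails and rates whose square roots are Lipschitz in the population, we couple the fluctuations to a Gaussian process with error $K^{-1/2}(\log K)^c$, uniformly in time and over all age intervals. This is optimal up to the value of $c$. The coupling rests on a Gaussian approximation of weakly dependent sums in the maximum norm, with an error polylogarithmic in the dimension.
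\end{abstract}

\maketitle

\section{Introduction}

When the members of a large population interact only through its size and composition, the population density follows a deterministic equation, and the deviations from it are asymptotically Gaussian. For age-structured populations this was shown by Oelschl\"ager \cite{Oel}, by Tran (see \cite{FT}), and by Fan, Hamza, Jagers and Klebaner for general branching processes with one \cite{FHJK1} or several \cite{FHJK} types. Our starting point is \cite[Theorem 2]{FHJK}, where the fluctuations converge in $W^{-4}$ and the rates are four times differentiable in age. That theorem does not cover a fertility which sets in at a given age, it does not describe the number of individuals in an age class, and it gives no error bound.

Without age structure much more is known. Using the construction of Koml\'os, Major and Tusn\'ady \cite{KMT}, Kurtz \cite{Kur} coupled the fluctuations of a density dependent Markov chain to their Gaussian limit with error $O(K^{-1/2}\log K)$; see also \cite[Chapter 11]{EK}, and \cite{Pro} for long time intervals. Barbour and Luczak \cite{BL} gave error bounds for countably many types. For interacting diffusions, Bourguin and Spiliopoulos \cite{BS} recently obtained the optimal rate for the law of one smooth statistic at one time. We know of no counterpart of Kurtz's theorem for age-structured populations. There are two obstacles. The noise is a field in two parameters, time and age, with an intensity that has no product form. Moreover, removing the interaction by thinning changes about $\sqrt K$ events, which by itself costs an error of order $K^{-1/4}$.

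This paper has two main results. Theorem \ref{T:CLT} extends the Central Limit Theorem of \cite{FHJK} to measurable rates and to the optimal range of Sobolev spaces. It also shows that no speed of convergence of the initial population is needed, if one centres at the deterministic solution issued from that population. Theorem \ref{T:SA} is a counterpart of Kurtz's theorem, uniform over times and age intervals. By Proposition \ref{P:opt}, its error cannot be reduced by more than a power of $\log K$, and its square root condition cannot be replaced by Lipschitz continuity of the rates. We do not determine the best power of the logarithm, and we do not treat the monogamous mating system of \cite{FHJK}.

The second part (Section \ref{S:Gauss}) contains the Gaussian coupling behind Theorem \ref{T:SA}. Appendix \ref{A:A} proves the results of Section \ref{S:Pop}, and Appendix \ref{A:B}, which is independent of it, proves those of Section \ref{S:Gauss}.

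\section{Multi-type population structure dynamics}\label{S:Pop}

\subsection{The model set-up}

The model is that of \cite{FHJK}. Time runs over $\T=[0,T]$, the set $\K$ of types is finite, and the founders have ages at most $a^*$. An individual has a state $s=(i,v)$, its type and age, in $\S=\K\times[0,\omega]$, where $\omega=T+a^*$. The measure $S^K_t$ has a unit mass at the state of each living individual, and $\bar S^K=S^K/K$. We write $(f,\mu)=\int f\,d\mu$, and $|\mu|$ for total variation. All parameters are jointly measurable.

We treat births and deaths together. An \emph{outcome} is a pair $y=(d,k)$, where $d\in\{0,1\}$ tells whether the individual dies and $k\in\mathbb N_0^{\K}$ is the litter it produces. Put $|y|=1+\sum_ik_i$. When the density is $\mu$, an individual in state $s$ meets outcome $y$ at rate $r^K_\mu(s,y)$. The first and second order parameters are
\[
h=\sum_yd\,r,\qquad n^i=\sum_yk_i\,r,\qquad w^{ii'}=\sum_yk_ik_{i'}\,r,\qquad \hat n^i=\sum_yd\,k_i\,r,
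\]
and we abbreviate $q=(h,(n^i))$ and $w=((w^{ii'}),(\hat n^i))$. The first three are as in \cite{FHJK}, and $\hat n^i$ is $h\widehat m^i$ there.

It is convenient to locate an individual by its type and birth time, $x=(i,\tau)\in E=\K\times[-a^*,T]$. At time $u$ we identify $x$ with the state $(i,u-\tau)$, and transfer measures and functions accordingly; parameters are set to zero where $\tau>u$. In these coordinates individuals do not move. An \emph{event} $\ev=(u,x,y)$ changes the population by
\[
J_\ev=\sum_ik_i\delta_{(i,u)}-d\,\delta_x .
\]
The mean effect of events is described by
\[
A_u[q]\rho=-h\rho+\sum_i(n^i,\rho)\,\delta_{(i,u)},\qquad |A_u[q]\rho|\le C\|q\|_\infty|\rho|,
\]
which is linear in $q$ and in $\rho$. The deterministic equation of \cite[Theorem 1]{FHJK} becomes
\begin{equation}\label{E:det}
\nu_t=\nu_0+\int_0^tA_u[q_{\nu_u}]\nu_u\,du .
\end{equation}
If $q_\mu$ is bounded and Lipschitz in total variation, Picard iteration gives a unique non-negative solution.

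Given a solution $\nu$, let $U_{u,t}$ be the propagator of the linear equation $\dot\rho_t=A_t[q_{\nu_t}]\rho_t$, and $U^*_{u,t}$ its dual. It is positive and bounded in total variation. Put
\[
\Pi_uf=\sum_{i,i'}f(i,u)f(i',u)w^{ii'}_{\nu_u}+h_{\nu_u}f^2-2f\sum_if(i,u)\hat n^i_{\nu_u},
\]
which is $\sum_y(f,J_\ev)^2r_{\nu_u}$ expressed through the parameters. Let $\cW$ be the centred Gaussian process for which $\sum_l(f_l,\cW_{t_l})$ has variance
\begin{equation}\label{E:var}
\int_0^T(\Pi_u\phi_u,\nu_u)\,du,\qquad \phi_u=\sum_l\1_{u\le t_l}U^*_{u,t_l}f_l .
\end{equation}
Our Gaussian approximations solve
\begin{equation}\label{E:G}
G_t=\zeta_t+\cW_t+\int_0^tU_{u,t}A_u[D_uG_u]\nu_u\,du .
\end{equation}
Here $\zeta$ accounts for the initial fluctuation, and $D_u$ is the derivative of $\mu\mapsto q_\mu$ at $\nu_u$. The integral is a measure of total variation at most $C\int_0^t\|D_uG_u\|_\infty du$. So in both settings below \eqref{E:G} has a unique continuous solution, which is a linear function of $\zeta+\cW$.

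\subsection{The limit theorems}

\subsubsection{Relevant spaces}

Let $W^{-\alpha}$, with norm $\|\cdot\|_{-\alpha}$, consist of the distributions in $H^{-\alpha}(\K\times\R)$ supported in $\S$, or in $E$. For integer $\alpha$ this is the space of \cite{FHJK}. The change of coordinates is an isometry, strongly continuous in time, so it does not affect convergence to a continuous limit. For $\alpha>1/2$ the map $x\mapsto\delta_x\in W^{-\alpha}$ is continuous. Hence $\|\rho\|_{-\alpha}\le C|\rho|$, and on sets bounded in total variation, which are relatively compact, the norm induces weak convergence. The embedding of $W^{-\alpha'}$ in $W^{-\alpha}$ is compact for $\alpha'<\alpha$.

An \emph{interval} is a set $I=\{i\}\times I'$, where $I'$ is a real interval. The Kolmogorov norm is
\[
\|\rho\|=\sup_{I}|\rho(I)|,
\]
and $\cB$ is the completion of the signed measures on $E$ in this norm. Finally, $L^\infty$ denotes bounded measurable functions, possibly vector-valued, with the supremum norm.

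\subsubsection{The Central Limit Theorem}

Fix $\alpha>1/2$, and let the initial populations be deterministic. We assume the following.
\begin{enumerate}
\item[(B0)] The series $\sum_y|y|^2r^K_\mu(s,y)$ is bounded and converges uniformly in $K,\mu,s$.
\item[(B1)] There is $q$ with $\sqrt K\sup_\mu\|q^K_\mu-q_\mu\|_\infty\to0$ and $\|q_\mu-q_{\mu'}\|_\infty\le C\|\mu-\mu'\|_{-\alpha}$. There is a weakly continuous $w$ with $\|w^K_{\mu_K}-w_\mu\|_\infty\to0$ whenever $\mu_K\to\mu$ weakly.
\item[(B2)] $\bar S^K_0\to\bar S_0$ weakly.
\end{enumerate}
Let $\bar S$ solve \eqref{E:det} from $\bar S_0$, and let $U$ and $\cW$ be associated with $\bar S$. Put $Z^K=\sqrt K(\bar S^K-\nu^K)$, with one of two choices of $\nu^K$.
\begin{itemize}
\item \emph{Intrinsic centring}: $\nu^K$ solves \eqref{E:det} from $\bar S^K_0$, and $\zeta=0$.
\item \emph{Classical centring}: $\nu^K=\bar S$, and we assume that $U_{0,\cdot}Z^K_0\to\zeta$ in $C(\T,W^{-\alpha})$.
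\end{itemize}
The last assumption is differentiability along the deterministic path.
\begin{enumerate}
\item[(B3)] There are uniformly bounded linear maps $D_t:W^{-\alpha}\to L^\infty$, strongly measurable in $t$, such that $\sqrt K\big(q_{\nu^K_t+z_K/\sqrt K}-q_{\nu^K_t}\big)\to D_tz$ in $L^\infty$ whenever $z_K\to z$ and the arguments are non-negative measures.
\end{enumerate}
For the classical centring (B3) follows from Fr\'echet differentiability at each $\bar S_t$. For the intrinsic one it follows from continuous differentiability. No regularity in age is assumed.

\begin{theorem}\label{T:CLT}
Under \textup{(B0)--(B3)}, with either centring, $Z^K$ converges weakly in $\D(\T,W^{-\alpha})$ to the continuous Gaussian process $G$ that solves \eqref{E:G} with $\nu=\bar S$.
\end{theorem}

\begin{remark}
Assume the hypotheses of \cite[Theorem 2]{FHJK}, and take $\alpha=4$. Then (B0), (B2), (B3) and the first half of (B1) hold for the classical centring. By formula \eqref{E:dual} below, $U^*_{0,t}$ is bounded on $W^4$, so convergence of $Z_0^K$ gives $\zeta$. For smooth rates, \eqref{E:G} is the variation of constants form of the limit equation in \cite{FHJK}. Thus that theorem is recovered, with one proviso: (B1) asks for weak continuity of the second moments, whereas \cite{FHJK} asks for Lipschitz continuity in total variation. The proviso cannot be avoided. If $w_\mu$ is a Lipschitz function of the total mass of the atoms of $\mu$, then $w_{\bar S^K_t}$ need not converge to $w_{\bar S_t}$.

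Under the same hypotheses, \eqref{E:detdiff} below and Gronwall's inequality show that the two centrings differ by $O(K^{-1/2})$ in $W^{-4}$. Hence (B3) also holds for the intrinsic centring, for all $\alpha\le4$, and the intrinsically centred fluctuations converge in every $W^{-\alpha}$ with $\alpha>1/2$.
\end{remark}

\begin{remark}
The range of $\alpha$ is optimal. Dirac masses do not belong to $W^{-1/2}$. In general the limit does not either: if individuals die at rate one without offspring and $\bar S_0$ is uniform, then $G_t$ is a multiple of white noise.
\end{remark}

\subsubsection{The strong approximation}

The next result is non-asymptotic, so we fix $K\ge2$ and drop it from the notation. Let $c_0\ge1$ and $L_y=c_0e^{-|y|/c_0}$. There are $N\le c_0K$ founders, whose states are independent and may be deterministic. Let $\nu$ be a solution of \eqref{E:det} with $q=q^K$ and $\nu_0=\E\bar S_0$, and put $Z=\sqrt K(\bar S-\nu)$, where now $\bar S=S/K$. Call a measure $\mu$ \emph{near} $\nu_t$ if $\|\mu-\nu_t\|\le1/c_0$.
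\begin{enumerate}
\item[(K0)] $r_\mu(s,y)\le L_y^2$ for all $\mu,s,y$.
\item[(K1)] $\big|\sqrt{r_\mu(s,y)}-\sqrt{r_{\mu'}(s,y)}\big|\le L_y\|\mu-\mu'\|$ for $\mu,\mu'$ near the same $\nu_t$.
\item[(K2)] There are linear maps $D_t:\cB\to L^\infty$ of norm at most $c_0$, with $D_tz(x)$ measurable in $(t,x)$ for each $z$, such that for $\mu$ near $\nu_t$,
\[
\|q_\mu-q_{\nu_t}-D_t(\mu-\nu_t)\|_\infty\le c_0\|\mu-\nu_t\|^2 .
\]
\end{enumerate}
These are conditions of the kind used in finite dimensions in \cite{Kur}. Let $\zeta$ be centred Gaussian, independent of $\cW$, with the covariance of $U_{0,\cdot}Z_0$. For deterministic founders $\zeta=0$. Let $G\in C(\T,\cB)$ solve \eqref{E:G}.

\begin{theorem}\label{T:SA}
Under \textup{(K0)--(K2)}, the processes $Z$ and $G$ can be defined on one probability space so that
\[
\P\Big(\sup_{t\le T}\|Z_t-G_t\|>\frac{C(\log K)^c}{\sqrt K}\Big)\le C\exp\Big(-\frac{\log^2K}{C}\Big).
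\]
Here $c$ is an absolute constant, and $C$ depends only on $c_0$, $T$ and the number of types.
\end{theorem}

In terms of head counts, the number of individuals of each type in each age interval equals $K\nu_t+\sqrt KG_t$, at all times, up to a power of $\log K$. Suppose that the rates do not depend on $K$ and that there are $K$ founders drawn from a fixed law. Then $\nu$ and the law of $G$ do not depend on $K$, and Theorem \ref{T:SA} is a Central Limit Theorem in the uniform norm with a speed of convergence.

\begin{proposition}\label{P:opt}
\textup{(a)} There are a model satisfying \textup{(K0)--(K2)} and $c'>0$ such that, for any couplings, $\P(\sup_t\|Z_t-G_t\|\ge c'K^{-1/2}\log K)\to1$.

\textup{(b)} For each $a\in[1,2)$ there is a model satisfying \textup{(K0)} and \textup{(K2)}, with $r_\mu$ Lipschitz and $\sqrt{r_\mu}$ H\"older of order $a/2$ in $\mu$, such that $K^{a/4}\|Z_T-G_T\|$ does not tend to zero in probability, for any couplings.
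\end{proposition}

\subsubsection{Applications: sexual reproduction}

Let the types be females and males, and let litters have a fixed law with an exponential tail. Suppose that a female of age $v$ gives birth, and that an individual in state $(i,v)$ dies childless, at the respective rates
\[
b(v)\,\phi\big(\mu(\{\text{male}\}\times[v_0,\omega])\big)\qquad\text{and}\qquad h(i,v)\,\psi\big(\mu(\K\times(v,\omega])\big).
\]
So fertility depends on the density of adult males, and mortality on competition from older individuals. Let $b,h$ be bounded and measurable, and let $\phi,\psi\ge0$ be $C^2$ on $\R$ and bounded together with their two derivatives. Then $\sqrt\phi$ and $\sqrt\psi$ are Lipschitz, and (K0)--(K2) hold. In general these rates are continuous neither in age nor with respect to any $W^{-\alpha}$, $\alpha>1/2$.

\section{Gaussian coupling in the maximum norm}\label{S:Gauss}

For vectors and tensors, $|\cdot|$ is the Euclidean norm and $|\cdot|_\infty$ the maximum norm. For matrices, $\|\cdot\|$ is the operator norm and $\preceq$ the semidefinite order. Given an $m\times m$ matrix $\Sigma\succeq0$, put $\Sigma_+=\Sigma+I$, and let $Q_k$, $k\ge0$, be the spectral projection of $\Sigma_+$ for the eigenvalues less than $2^{k+1}$.

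\begin{theorem}\label{T:Stein}
Let $a_j,\eta_j$, $1\le j\le N$, be square integrable random vectors in $\R^m$. Put $X=\sum_ja_j$, and suppose that $\E[a_j\mid X-a_j-\eta_j]=0$ for every $j$. Let the $a_j$ be measurable with respect to a $\sigma$-field $\cH$. Let $\kappa\ge1$, $p\ge2+\log m+\log_2\|\Sigma_+\|$ and $\eta_j'=\eta_j\1_{|\eta_j|\le\kappa}$. Suppose that on an event $\Omega_0\in\cH$, for all $j$, all $k$ and all matrices $\sT$ with $m$ columns,
\begin{gather}
|a_j|\le\kappa,\qquad \sum_ja_j^{\otimes2}\preceq\kappa^2\Sigma_+,\qquad\Big\|Q_k\Big(\sum_ja_j^{\otimes2}-\Sigma\Big)Q_k\Big\|\le\kappa2^{k/2},\tag{G1}\\
\big|\E[\eta_j'\mid\cH]\big|\le\frac{\kappa}{\sqrt N},\qquad \E\big[|\sT\eta_j'|\,\big|\,\cH\big]\le\frac{\kappa}{\sqrt N}\,\big\|\sT\Sigma_+^{1/2}\big\|_{HS}.\tag{G2}
\end{gather}
Then $X$ can be coupled with $Y\sim\mathrm N(0,\Sigma)$ so that, for an absolute constant $C$,
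\[
\P\big(|X-Y|_\infty>C\kappa^3p^3\big)\le3e^{-p}+\mathcal E,
\]
where
\[
\mathcal E=\E\Big[\Big(\tr\Sigma+\sum_j|a_j|^2\Big)\1_{\Omega_0^c}\Big]+\sum_j\E\big[|a_j||\eta_j|(\1_{\Omega_0^c}+\1_{|\eta_j|>\kappa})\big].
\]
\end{theorem}

In the application, $a_j$ is the contribution of one family and $\eta_j$ is its influence on all the others. The conditional expectation hypothesis is a Stein coupling in the sense of Chen and R\"ollin \cite{CR}. Stein's method was brought to strong approximation by Chatterjee \cite{Cha}. Our use of Hermite expansions and hypercontractivity follows Bonis \cite{Bon}. Coupling bounds in the Euclidean norm, from Zhai \cite{Zhai} to the recent \cite{FSWW}, necessarily contain a factor $\sqrt m$. To avoid it we split each summand along the spectrum of $\Sigma$, and integrate by parts only its components of larger variance.

Independent summands correspond to $\eta_j=0$, and give the following by-product. Tusn\'ady \cite{Tus} proved a bound of this form for the uniform law on the square. For $d\ge3$, the rates known to us \cite{Rio,CY} are slower by a power of $n$.

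\begin{corollary}\label{C:emp}
Let $F_n$ be the empirical distribution function of a sample of size $n\ge2$ from any distribution function $F$ on $\R^d$, and let $B$ be the Gaussian limit of $\sqrt n(F_n-F)$. For each $a>0$ there is a coupling with
\[
\P\big(\|\sqrt n(F_n-F)-B\|_\infty>Cn^{-1/2}(\log n)^{6+3d/2}\big)\le Cn^{-a},\qquad C=C(a,d).
\]
\end{corollary}

\appendix

\section{Appendices for Section \ref{S:Pop}}\label{A:A}

Constants $C$ do not depend on $K$ and may change from line to line. Let $\sN$ be the counting measure of events, $\Lambda=r^K_{\bar S^K_u}(\ev)\,S^K_u(dx)\,du$ its compensator, and $M=\sN-\Lambda$. Let $\nu^K$ solve \eqref{E:det}, with propagator $U^K$. Variation of constants, applied path by path, gives
\begin{equation}\label{E:Duh}
Z^K_t=U^K_{0,t}Z^K_0+\cN^K_t+\int_0^tU^K_{u,t}A_u[g^K_u]\bar S^K_u\,du,
\end{equation}
where
\[
\cN^K_t=K^{-1/2}\int_{u\le t}U^K_{u,t}J_\ev\,M(d\ev),\qquad g^K_u=\sqrt K\big(q^K_{\bar S^K_u}-q_{\nu^K_u}\big).
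\]

\subsection{Proof of the Central Limit Theorem}

\subsubsection{Preliminary estimates}

The following lemma replaces smoothness of the rates. It uses only that an individual passes through each age at most once.

\begin{lemma}\label{L:avg}
\textup{(a)} If $f$ is continuous, then $U^*_{u,t}f$ is continuous on $\{\tau\le u\}$.

\textup{(b)} Let $\rho^K_u$ be non-negative measures on $\{\tau\le u\}$ with $\rho^K_u\to\bar S_u$ weakly for each $u$. Suppose that $\rho^K_u\le\bar\rho^K$ for all $u$, where $\sup_K|\bar\rho^K|<\infty$. Let $u\mapsto g_u\in L^\infty(\S)$ be Bochner integrable, and let $\psi_u(x)$ be bounded, measurable, and continuous in $x$ on $\{\tau\le u\}$. Then $\int_0^T(g_u\psi_u,\rho^K_u-\bar S_u)\,du\to0$.
\end{lemma}

\begin{proof}
(a) For $x=(i,\tau)$ put $\pi_{u,t}(x)=\exp(-\int_u^th_{\bar S_{u'}}(i,u'-\tau)du')$. Then
\begin{equation}\label{E:dual}
U^*_{u,t}f(x)=\pi_{u,t}(x)f(x)+\sum_{i'}\int_u^t\pi_{u,u'}(x)\,n^{i'}_{\bar S_{u'}}(i,u'-\tau)\,U^*_{u',t}f(i',u')\,du'.
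\end{equation}
By (B1), $u'\mapsto q_{\bar S_{u'}}\in L^\infty(\S)$ is continuous. Approximating it by step functions and using continuity of translations in $L^1$, we see that $q_{\bar S_{u'}}(i,u'-\tau)$, as an element of $L^1(du')$, is continuous in $\tau$. So \eqref{E:dual} is continuous in $\tau$.

(b) It suffices to treat $g_u=\1_B(u)g$. For continuous $g$ the claim follows by dominated convergence. For any $g$,
\[
\int_0^T(|g|,\rho^K_u)\,du\le\int\bar\rho^K(dx)\int|g(i,u-\tau)|\,du\le C\|g\|_{L^1(\S)} .
\]
The same holds for $\bar S$, which is dominated by $\bar S_0$ plus a multiple of Lebesgue measure. Now approximate $g$ in $L^1(\S)$ by continuous functions.
\end{proof}

With either centring,
\begin{equation}\label{E:detdiff}
\nu^K_t-\bar S_t=U_{0,t}(\nu^K_0-\bar S_0)+\int_0^tU_{u,t}A_u[q_{\nu^K_u}-q_{\bar S_u}]\nu^K_u\,du .
\end{equation}
The first term on the right tends weakly to zero by Lemma \ref{L:avg}(a). It is bounded and equi-Lipschitz in total variation, so it tends to zero in $C(\T,W^{-\alpha})$. By (B1) and Gronwall's inequality, so does $\nu^K-\bar S$. Consequently $U^K\to U$ uniformly, in the operator norm for total variation.

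\subsubsection{Tightness of $Z^K$}

Let $\bar\rho^K$ be $K^{-1}$ times the counting measure of all individuals born by time $T$. It dominates $\bar S^K_u$, and $\E|\bar\rho^K|\le C$ by (B0). Fix $\alpha'\in(1/2,\alpha)$ and write
\[
\cN^K_t=\mathcal M^K_t+\int_0^tA_u[q_{\nu^K_u}]\cN^K_u\,du,\qquad\mathcal M^K_t=K^{-1/2}\int_{u\le t}J_\ev\,M(d\ev).
\]
Both $\mathcal M^K_t$ and $A_u[q_{\nu^K_u}]\cN^K_u$ are integrals against $K^{-1/2}M$ of $W^{-\alpha'}$-valued functions of norm at most $C|y|$. By the isometry they have bounded second moments in $W^{-\alpha'}$. The time integral above is therefore H\"older continuous in $W^{-\alpha'}$ with a tight constant, and so it is tight in $C(\T,W^{-\alpha})$.

The increment of $\mathcal M^K$ over a time $\delta$ following a stopping time has second moment at most $C\delta$. Aldous's criterion and the compact embedding make $\mathcal M^K$ tight in $\D(\T,W^{-\alpha})$. By (B0), the expected number of events with $|y|>\epsilon\sqrt K$ tends to zero for each $\epsilon>0$. Thus $\cN^K$ is C-tight.

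By (B1), $\|g^K_u\|_\infty\le C\|Z^K_u\|_{-\alpha}+o(1)$. Gronwall's inequality in \eqref{E:Duh} shows that $\sup_t\|Z^K_t\|_{-\alpha}$ is tight. The last term of \eqref{E:Duh} is then Lipschitz in total variation, with a tight constant. Hence $Z^K$ is C-tight, and in particular $\bar S^K\to\bar S$ uniformly in probability.

\subsubsection{Convergence of $\cN^K$ and $Z^K$}

For smooth $f_l$, the sum $\sum_l(f_l,\cN^K_{t_l})$ is the terminal value of the martingale with integrand $K^{-1/2}(\phi^K_u,J_\ev)$, where $\phi^K$ is defined as in \eqref{E:var} from $U^K$. Now $\phi^K\to\phi$ uniformly, and $h^K,w^K$ evaluated at $\bar S^K_u$ converge in $L^\infty$ to their values at $\bar S_u$. By Lemma \ref{L:avg}, applied along almost surely convergent subsequences, the predictable quadratic variation converges in probability to \eqref{E:var}. Lindeberg's condition follows from (B0). The martingale central limit theorem gives $\cN^K\Rightarrow\cW$.

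Along a subsequence, realise $(Z^K,\cN^K,|\bar\rho^K|)$ so that it converges almost surely, with $Z^K\to G$ and $\cN^K\to\cW$. By (B1) and (B3), $g^K_u\to D_uG_u$ boundedly in $L^\infty$. Test the last term of \eqref{E:Duh} against a smooth $f$. We may replace $g^K_u$ by $D_uG_u$ and $U^K$ by $U$, and then, by Lemma \ref{L:avg}, $\bar S^K_u$ by $\bar S_u$. So $G$ solves \eqref{E:G}. Uniqueness completes the proof of Theorem \ref{T:CLT}. \qed

\subsection{Proof of the strong approximation}

We may assume that $K$ is large. We first modify the rates slightly and embed the population in a forest of independent families. We then apply Theorem \ref{T:Stein} to the noise in \eqref{E:Duh}, and finally linearise the feedback.

\subsubsection{Conventions and tools}

Put $\ell=\log^2K$. An event holds \emph{with high probability} (w.h.p.) if its complement has probability at most $Ce^{-\ell/C}$. This property survives $K^C$ intersections. We write $\lesssim$ for an inequality, between numbers or matrices, up to a factor $C\ell^c$ with $c$ absolute. We write $\xi\prec a$ if, for some absolute $c$ and each fixed $b\ge1$, $\|\xi\|_{L^{b\ell}}\le C_b\ell^ca$. This implies $|\xi|\lesssim a$ w.h.p. It is preserved by products, conditional expectations, integrals over $\T$, and maxima of $K^C$ variables. We use two standard inequalities.

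\smallskip\noindent(T1) \cite{Bur} A Hilbert-valued martingale $Y$ started at zero satisfies $\|Y_T\|_p\le p\|[Y]_T^{1/2}\|_p$ for $p\ge2$. For an increasing jump process $Y$ with continuous compensator $\tilde Y$, we have $[Y-\tilde Y]_T\le Y_T\max\Delta Y$, and so $\|Y_T\|_p\le2\|\tilde Y_T\|_p+p^2\|\max\Delta Y\|_p$.

\smallskip\noindent(T2) \cite{Tro} Let $Y_j$ be independent $m\times m$ matrices with $0\preceq Y_j\preceq bI$ and $\|\sum\E Y_j\|\le b'$. Then $\|\sum(Y_j-\E Y_j)\|\le C(\sqrt{bb'x}+bx)$ with probability at least $1-2me^{-x}$. In this appendix $x=\ell$.

\begin{lemma}\label{L:Yule}
Let $Y>0$ be an increasing jump process which, for each outcome $y$, jumps by $|y|$ at a rate at most $C_0L_y^2Y$. Then $\E e^{Y_T/C}\le e^{Y_0/c_0}$, where $C$ depends only on $C_0,c_0,T$ and $\K$.
\end{lemma}

\begin{proof}
For $0\le\theta\le1/c_0$ we have $C_0\sum_yL_y^2(e^{\theta|y|}-1)\le C'\theta$. Hence $\exp(e^{-C't}Y_t/c_0)$ is a non-negative local supermartingale.
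\end{proof}

\subsubsection{A modified process and its envelope}

Put
\[
\epsilon=\ell^3/\sqrt K,\qquad\epsilon_1=\ell^2\epsilon,\qquad\delta=1/\ell .
\]
The retraction $\chi_u(\mu)=\nu_u+(\mu-\nu_u)\min(1,\epsilon/\|\mu-\nu_u\|)$ is $2$-Lipschitz and preserves non-negativity. For $\ev=(u,x,y)$ define
\[
\tilde r_\mu(\ev)=r_{\chi_u(\mu)}(\ev)+L_y^2\epsilon_1^2,\qquad r^0(\ev)=\tilde r_{\nu_u}(\ev),\qquad
\vartheta_\ev(\mu)=\frac{\tilde r_\mu(\ev)}{r^0(\ev)},\qquad\beta_\ev=\frac{L_y}{\sqrt{r^0(\ev)}} .
\]
Then $\beta_\ev\le1/\epsilon_1\le\sqrt K$, and each of $r^0$, $\beta r^0$ and $\beta^2r^0$ is at most $2L_y^2$. By (K1), $|\sqrt{\vartheta_\ev}-1|\le\beta_\ev\epsilon\le\ell^{-2}$, so that
\begin{equation}\label{E:thr}
|\vartheta_\ev(\mu)-1|\le3\beta_\ev\epsilon\le\delta/2,\qquad|\vartheta_\ev(\mu)-\vartheta_\ev(\mu')|\le5\beta_\ev\|\mu-\mu'\|.
\end{equation}
From now on $S$, $Z$, $\sN$, $\Lambda$ and $M$ refer to the population with rates $\tilde r$, while $\nu$, $U$ and $G$ are unchanged. Lemma \ref{L:true} will justify this replacement.

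The \emph{envelope} is the branching process, started from the founders, in which nobody dies and each individual has events at rate $(1+\delta)r^0(\ev)$, every event adding its litter. Each event carries an independent mark $z_\ev$, uniform on $[0,1+\delta]$. The $N$ marked families are independent.

A \emph{version} of the population runs through the events in order of time. It accepts an event, with its full effect including death, if the individual concerned is alive in that version and the mark is below a threshold. We use three kinds of versions.
\begin{itemize}
\item The main version has thresholds $\vartheta_\ev=\vartheta_\ev(\bar S_{u-})$. It realises $S$.
\item The $j$-deleted version $S^{(j)}$ omits founder $j$ and has thresholds $\vartheta^{(j)}_\ev=\vartheta_\ev(S^{(j)}_{u-}/K)$.
\item The frozen version has threshold $1$. Its families are independent.
\end{itemize}

Let $\hat\sN_j$ count the envelope events of family $j$, let $\hat\Lambda_j$ be its compensator, and put $\gamma_j=\hat\sN_j+\hat\Lambda_j$. Omitting $j$ means summing over it. In each version, the events and the compensator of family $j$ are dominated by $\hat\sN_j$ and $\hat\Lambda_j$. Put
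\[
F_j=1+\int|y|\,d\hat\sN_j,\qquad F=\sum_jF_j,\qquad\Theta_j=\int\beta\,d\hat\sN_j .
\]
Then $\int|y|\,d\gamma_j\le CF_j$ and $\int|y|^2d\gamma_j\le CF_j^2$. By Lemma \ref{L:Yule}, $\E e^{F_j/C}\le C$. Hence $\|F_j\|_p\le Cp$, $\max_jF_j\le\ell$ w.h.p., and $\P(F>C_1K)\le e^{-K}$ for some $C_1$. The second part of (T1) gives
\begin{equation}\label{E:env}
\int\beta^2d\hat\sN\prec K,\qquad\sum_j\Theta_j^2\le\max_jF_j\int\beta^2d\hat\sN\prec K,\qquad\int_{t<u\le t+1/K}|y|\,d\gamma\prec1 .
\end{equation}
The last bound also holds for the supremum over $t$.

\subsubsection{Bounds on the norm of $Z$}

Let $\bar\nu$ be $\nu_0$ plus Lebesgue measure on $\K\times(0,T]$, so that $\nu_t\le C\bar\nu$. Partition $E$ into at most $CK$ intervals $E_l$, called cells, listed by type and then by birth time. We choose them so that each is either a point or \emph{small}, meaning $\bar\nu(E_l)\le1/K$. Choose also at most $CK$ grid times $0=t_0<t_1<\dots$ ending at $T$, with steps at most $1/K$. For a path $\rho$ in $\cB$, let $\|\rho\|_{\rm grid}$ be the maximum of $|\rho_t(I)|$ over grid times $t$ and intervals $I$ that are unions of cells. Put
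\[
\osc(\rho)=\sup_t\ \sup_{I\subset\text{a small cell}}|\rho_t(I)|+\sup_{|t-t'|\le1/K}\|\rho_t-\rho_{t'}\| .
\]
Then
\begin{equation}\label{E:grid}
\sup_t\|\rho_t\|\le\|\rho\|_{\rm grid}+2\osc(\rho).
\end{equation}

Write $\cX_t=U_{0,t}Z_0+\cN_t$ and $\cG=\zeta+\cW$. Equation \eqref{E:Duh} reads
\begin{equation}\label{E:Duh2}
Z_t=\cX_t+\int_0^tU_{u,t}A_u[g_u]\bar S_u\,du,\qquad g_u=\sqrt K(\tilde q_{\bar S_u}-q_{\nu_u}),
\end{equation}
where $\tilde q$ is formed from $\tilde r$. By (K0) and (K1), $\|g_u\|_\infty\le C\min(\|Z_u\|,\ell^3)+1$.

\begin{lemma}\label{L:osc}
The quantities $\osc(\cX)$, $\osc(\cG)$ and $\sup_t\max_{E_l\,\mathrm{small}}|Z_t|(E_l)$ are $\prec K^{-1/2}$.
\end{lemma}

\begin{proof}
The propagator creates mass at a bounded rate. So for a small cell, and for $t,t'\ge u$,
\begin{equation}\label{E:U}
|U_{u,t}\rho|(E_l)\le|\rho|(E_l)+C|\rho|/K,\qquad|U_{u,t}\rho-U_{u,t'}\rho|\le C|t-t'||\rho| .
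\end{equation}
The number of envelope individuals in $E_l$ is $\prec1$, by Bernstein's inequality for the founders and by \eqref{E:env} for the others. This proves the claim for $Z$. Since individuals die at most once and at a bounded rate, it also gives $\int|J_\ev|(E_l)\,d(\sN+\Lambda)\prec1$. Now bound $M$ by $\sN+\Lambda$, and use \eqref{E:U}, \eqref{E:env} and $\int|y|\,d\gamma\le CF\prec K$. This proves the claim for $\cX$.

In the variance formulae for $\zeta$ and $\cW$, bound one factor of each square by $C|y|$, or by $C$ in the case of $\zeta$. Then use $\nu_u\le C\bar\nu$ and the bounded rate of creation of mass. This gives
\[
\E\big(\cG_t(I)-\cG_{t'}(I')\big)^2\le C\big(|t-t'|+\bar\nu(I\triangle I')\big).
\]
This pseudometric has polynomial covering numbers. Dudley's entropy bound and Gaussian concentration show that $\cG$ has a version in $C(\T,\cB)$, with values in a separable subspace, and that $\osc(\cG)\prec K^{-1/2}$.
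\end{proof}

\begin{lemma}\label{L:apriori}
Let $\varphi$ be a deterministic measurable function from $E$ to the unit ball of a Euclidean space. Then $|(\varphi,Z_t)|\prec1$, uniformly in $t$, $\varphi$ and the dimension. Moreover $\sup_t\|Z_t\|\prec1$, and $\sup_t\|Z_t\|\le C\ell^2$ w.h.p.
\end{lemma}

\begin{proof}
Reveal first the founders, one at a time, and then the events. In this way $(\varphi,\cX_t)$ is the terminal value of a martingale with quadratic variation at most $CK^{-1}\sum_jF_j^2$. By (T1), $\|(\varphi,\cX_t)\|_p\le Cp^2$. With \eqref{E:grid} and Lemma \ref{L:osc}, the $L^{b\ell}$ norm of $\sup_t\|\cX_t\|$ is at most $C_b\ell^2$. The integral in \eqref{E:Duh2} has total variation at most $C\ell^3F/K\prec1$, which gives the first two claims. The third follows from Gronwall's inequality on the event $\{F\le C_1K\}$.
\end{proof}

\begin{lemma}\label{L:true}
The population $S'$ with the original rates can be coupled to $S$ so that $\sup_t|S'_t-S_t|\le C\ell^{10}$ w.h.p.
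\end{lemma}

\begin{proof}
Use the same founders, and let an individual alive in both populations have common events at the smaller of its two rates. Let $Y$ be $K\epsilon_1^2=\ell^{10}$ plus the sum of $|y|$ over the events that have occurred in only one population. At most $Y$ individuals are alive in only one of them. Stop when $\|Z\|>\ell^3$, or $|S|>C_1K$, or $Y>K/(2c_0)$. Until then $\chi_u(\bar S_u)=\bar S_u$, and both densities are near $\nu_u$. So unshared events with outcome $y$ occur at a rate at most
\[
2L_y^2Y+C_1K\big(2L_y^2Y/K+L_y^2\epsilon_1^2\big)\le CL_y^2Y .
\]
By Lemma \ref{L:Yule}, the stopped process stays below $C\ell^{10}$ w.h.p. With Lemma \ref{L:apriori}, w.h.p.\ there is no stopping.
\end{proof}

\subsubsection{Coupling of the noise}

\begin{proposition}\label{P:noise}
There is a coupling with $\sup_t\|\cX_t-\cG_t\|\lesssim K^{-1/2}$ w.h.p.
\end{proposition}

\begin{proof}
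\emph{Step 1: reduction to Theorem \ref{T:Stein}.} As in \cite{KMT,Tus}, we pass to dyadic blocks. For a path $\rho$, with $\rho_{t_{-1}}=0$, let
\[
\cV(\rho)=\Big(\sum_{l\in B'}(\rho_{t_l}-\rho_{t_{l-1}})(B)\Big)_{B,B'}\in\R^m,\qquad m\le CK^2 .
\]
Here $B$ runs over the dyadic blocks of consecutive cells, and $B'$ over the dyadic blocks of time indices. An index lies in $O(\log K)$ blocks, and a range of indices is a disjoint union of $O(\log K)$ blocks. Therefore
\[
\|\rho\|_{\rm grid}\le C\ell\,|\cV(\rho)|_\infty,\qquad|\cV(\rho)|\le C\ell\sum_l|\rho_{t_l}-\rho_{t_{l-1}}| .
\]
Let $x_j$ be the location of founder $j$, let $M_j$ be the part of $M$ due to family $j$, and put
\[
v(\ev)=\cV\big(t\mapsto\1_{u\le t}U_{u,t}J_\ev\big),\qquad a^{\rm in}_j=\cV\big(U_{0,\cdot}(\delta_{x_j}-\E\delta_{x_j})\big),\qquad a_j=a_j^{\rm in}+\int v\,dM_j .
\]
By \eqref{E:U}, $|v(\ev)|\le C\ell|y|$ and $|a_j^{\rm in}|\le C\ell$. We have $X:=\sum_ja_j=\sqrt K\cV(\cX)$, while $\sqrt K\cV(\cG)$ is centred Gaussian with covariance
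\[
\Sigma=\sum_j\E(a_j^{\rm in})^{\otimes2}+K\int\sum_yv(\ev)^{\otimes2}\,r_{\nu_u}(\ev)\,\nu_u(dx)\,du .
\]
By \eqref{E:grid} and Lemma \ref{L:osc}, it suffices to couple these two vectors within $\lesssim1$ in the maximum norm, w.h.p. The coupling then extends to the processes through their conditional laws.

Define $a_j^0$ and $a^{(j)}_{j'}$ like $a_j$ and $a_{j'}$, from the frozen and the $j$-deleted versions. Put $\eta_j=\sum_{j'\ne j}(a_{j'}-a^{(j)}_{j'})$. Then $X-a_j-\eta_j$ is a function of the marked families other than $j$. If these are revealed at time zero, the marked events of family $j$ keep their compensator. Hence $\E[a_j\mid X-a_j-\eta_j]=0$.

Let $\cH$ be generated by the envelope without its marks, together with the indicators $\1\{z_\ev\le\vartheta_\ev\}$ of all its events. The main version, and with it the $a_j$, are $\cH$-measurable. Each $\vartheta_\ev$ is determined by the envelope and the earlier indicators. So, given $\cH$, the marks are independent, and each is uniform on its side of $\vartheta_\ev$. By \eqref{E:thr}, both sides have length at least $\delta/2$.

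\smallskip\emph{Step 2: domination.} Put $\Gamma_j=(a_j^{\rm in})^{\otimes2}+\int v^{\otimes2}d\gamma_j$. By the Cauchy--Schwarz inequality, both $a_j^{\otimes2}$ and $(a_j^0)^{\otimes2}$ are $\preceq CF_j\Gamma_j$. Also $\|\Gamma_j\|\le C\ell^2F_j^2$.

Let $\Sigma^0=\sum_j\E(a_j^0)^{\otimes2}$. It is given by the formula for $\Sigma$, with $r_{\nu_u}$ replaced by $r^0$ and $\nu$ by the mean density of the frozen version. These replacements change the rate by $L_y^2\epsilon_1^2$, and the density by $O(\epsilon_1^2)$ in total variation. Therefore $\|\Sigma^0-\Sigma\|\lesssim1$.

Let $m_g$ and $\hat m_g$ be the mean measures of all individuals of generation $g$ in the frozen version and in the envelope. In the frozen version an individual survives from $\tau^+=\max(\tau,0)$ to $u$ with probability at least $e^{-C(u-\tau^+)}$. Induction on $g$ gives
\[
m_g(dx)\ge(1+\delta)^{-g}e^{-C\tau^+}\hat m_g(dx).
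\]
On $\{F_j\le\ell\}$ family $j$ has at most $\ell$ generations, and $(1+\delta)^\ell\le e$. It follows that
\begin{equation}\label{E:meandom}
\sum_j\E[\Gamma_j\1_{F_j\le\ell}]\preceq C\Sigma^0\lesssim\Sigma_+ .
\end{equation}
Apply (T2) to the independent matrices $\Sigma_+^{-1/2}\Gamma_j\Sigma_+^{-1/2}\1_{F_j\le\ell}$. We obtain, w.h.p.,
\begin{equation}\label{E:dom}
\sum_j\Gamma_j\lesssim\Sigma_+ .
\end{equation}
This gives the first two parts of (G1) w.h.p., with $\kappa\lesssim1$.

\smallskip\emph{Step 3: the third part of} (G1). Apply (T2) to $(Q_ka_j^0)^{\otimes2}\1_{F_j\le\ell}$. The truncation changes the sum of the means by at most $1$, so w.h.p.
\[
\Big\|Q_k\Big(\sum_j(a_j^0)^{\otimes2}-\Sigma\Big)Q_k\Big\|\lesssim2^{k/2}.
\]
It remains to replace $a_j^0$ by $a_j$. Let $B_j$ be the event that family $j$ has a mark with $|z_\ev-1|\le3\beta_\ev\epsilon$. Given the unmarked envelope, its probability is at most $6\epsilon\Theta_j$. Let $f$ be a unit vector in the range of $Q_k$. By the Cauchy--Schwarz inequality, \eqref{E:env} and \eqref{E:meandom},
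\[
\sum_j\E\big[\1_{B_j}\1_{F_j\le\ell}\,f^{\top}\Gamma_jf\big]\lesssim\epsilon\Big(\sum_j\E\Theta_j^2\Big)^{1/2}\Big(\sum_j\E[\1_{F_j\le\ell}f^\top\Gamma_jf]\Big)^{1/2}\lesssim2^{k/2}.
\]
By (T2), $\|\sum_j\1_{B_j}Q_k\Gamma_jQ_k\|\lesssim2^{k/2}$ w.h.p. This bounds the contribution of the families for which $B_j$ occurs.

Off $B_j$, by \eqref{E:thr}, family $j$ has the same accepted events in the main and frozen versions. Only the compensators differ, and
\[
|a_j-a_j^0|\le3\epsilon\int|v|\beta\,d\hat\Lambda_j\le C\epsilon\ell F_j .
\]
Summing over these families and using \eqref{E:dom}, w.h.p.\ for all such $f$,
\[
\Big|\sum\big((f\cdot a_j)^2-(f\cdot a_j^0)^2\big)\Big|\le\Big(\sum|a_j-a_j^0|^2\Big)^{1/2}\Big(\sum\big(f\cdot(a_j+a_j^0)\big)^2\Big)^{1/2}\lesssim2^{k/2}.
\]

\smallskip\emph{Step 4: the influence of one family.} Let $Y^j_t$ be $1$ plus the sum of $|y|$ over the events up to time $t$ that are accepted in exactly one of $S$ and $S^{(j)}$. At most $Y^j$ individuals are alive in only one of the two. So by \eqref{E:thr},
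\begin{equation}\label{E:flip}
|\vartheta_\ev-\vartheta_\ev^{(j)}|\le5\beta_\ev Y^j_{u-}/K .
\end{equation}
While $|S|\le C_1K$, the process $Y^j$ therefore satisfies the hypothesis of Lemma \ref{L:Yule}. Since also $Y^j_T\le1+F$ and $\P(F>C_1K)\le e^{-K}$, we get $Y^j_T\prec1$.

Call family $j'\ne j$ \emph{affected} if one of its events is accepted in exactly one of $S$ and $S^{(j)}$. At most $Y^j_T$ families are affected. The first such event in a family has its mark between $\vartheta_\ev$ and $\vartheta^{(j)}_\ev$. Condition on $\cH$ and on the earlier marks, which determine $\vartheta_\ev^{(j)}$. By \eqref{E:flip}, the mark falls there with probability at most $10\beta_\ev Y^j_{u-}/(\delta K)$. Thus
\[
\pi_{jj'}:=\P(j'\text{ is affected}\mid\cH)\le10\ell\,\Theta_{j'}\,\E[Y^j_T\mid\cH]/K,
\]
and \eqref{E:env} gives
\begin{equation}\label{E:pi}
\sum_{j'\ne j}F_{j'}^2\pi_{jj'}^2\prec1/K .
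\end{equation}

An unaffected family contributes to $\eta_j$ only through its compensators. Hence, for any matrix $\sT$,
\[
|\sT\eta_j|\le2\sum_{j'\text{ affected}}\int|\sT v|\,d\gamma_{j'}+\frac{5Y^j_T}{K}\int|\sT v|\beta\,d\hat\Lambda .
\]
Taking $\sT=I$ gives $|\eta_j|\prec1$. For general $\sT$, condition on $\cH$ and use the Cauchy--Schwarz inequality, with $\int\beta^2d\hat\Lambda\le CF$:
\[
\E\big[|\sT\eta_j|\,\big|\,\cH\big]\le C\bigg\{\Big(\sum_{j'}F_{j'}\pi_{jj'}^2\Big)^{1/2}+\frac{F^{1/2}\,\E[Y^j_T\mid\cH]}{K}\bigg\}\Big(\int|\sT v|^2d\gamma\Big)^{1/2}.
\]
By \eqref{E:pi} and \eqref{E:dom}, w.h.p.\ this is $\lesssim K^{-1/2}\|\sT\Sigma_+^{1/2}\|_{HS}$ for all $\sT$. This is the second part of (G2).

For the first part, write $\eta_j$ as the integral of $v\Delta$ against the compensated point process of marked envelope events. Here $\Delta$ is predictable: it is the difference of the acceptance indicators in $S$ and $S^{(j)}$, and is zero on family $j$. Let $\bar\Delta$ be obtained from $\Delta$ by averaging the current mark and all earlier marks, each uniformly over its side of the threshold in the main version. Those sides are determined by the past and by the current mark, so $\bar\Delta$ is again predictable.

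By Step 1, conditioning on $\cH$ replaces $\Delta$ by $\bar\Delta$ in the sum over events. It does the same in the compensator, because averaging over each side preserves the integral over the current mark. So $\E[\eta_j\mid\cH]$ is the terminal value of the martingale with integrand $v\bar\Delta$. At an event of family $j'$ we have $|\bar\Delta|\le\pi_{jj'}$. The quadratic variation is therefore at most $C\ell^2\sum_{j'}F_{j'}^2\pi_{jj'}^2$. By (T1) and \eqref{E:pi}, $|\E[\eta_j\mid\cH]|\prec K^{-1/2}$.

\smallskip\emph{Step 5: conclusion.} Take $\kappa=C\ell^c$ large enough for all the preceding bounds, and such that $\P(|\eta_j|>\kappa)\le e^{-\ell}$. Markov's inequality gives $\E[|\eta_j-\eta_j'|\mid\cH]\le1/K$ w.h.p. Since $N\le c_0K$, (G1) and (G2) hold on an event $\Omega_0\in\cH$ of high probability. All the variables in $\mathcal E$ have second moments at most $K^C$, so $\mathcal E\le Ce^{-\ell/C}$. Theorem \ref{T:Stein} with $p=\ell$ completes the proof.
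\end{proof}

\subsubsection{Linearisation of the feedback}

Choose $x_l\in E_l$, and put $\cJ\rho=\sum_l\rho(E_l)\delta_{x_l}$. By Lemmas \ref{L:osc} and \ref{L:apriori},
\begin{equation}\label{E:J}
\sup_u\|Z_u-\cJ Z_u\|\prec K^{-1/2},\qquad\sup_u\|D_u\cJ Z_u\|_\infty\prec1 .
\end{equation}
The following estimate handles the lack of regularity in age.

\begin{lemma}\label{L:bil}
The process $\cR_t=\int_0^tU_{u,t}A_u[D_u\cJ Z_u]Z_u\,du$ satisfies $\sup_t\|\cR_t\|\prec1$.
\end{lemma}

\begin{proof}
We have $\sup_u|Z_u|\prec\sqrt K$. Together with \eqref{E:U}, \eqref{E:J} and Lemma \ref{L:osc}, this gives $\osc(\cR)\prec K^{-1/2}$. By \eqref{E:grid} it remains to bound $\cR_t(I)$ for fixed $t$ and $I$.

For a dyadic block $B$ of cells, let $x_B$ be the point $x_l$ of its first cell, and $B^+$ its parent block. Put $e_B=\delta_{x_B}-\delta_{x_{B^+}}$, and $e_B=\delta_{x_B}$ for the root. Telescoping gives $\cJ\rho=\sum_B\rho(B)e_B$. For a given interval $I'$, at most four blocks of each level have $e_B(I')\neq0$. Hence $\|\sum_B\pm e_B\|\le C\log K$ for all choices of signs. It follows that $\sum_B|D_ue_B(x)|\le C\log K$ for every $x$. Now
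\[
\cR_t(I)=\int_0^t(\varphi,Z_u)\cdot(\psi_u,Z_u)\,du,
\]
where
\[
\varphi(x)=(\1_B(x))_B,\qquad\psi_u(x)=\big((U_{u,t}A_u[D_ue_B]\delta_x)(I)\big)_B .
\]
Both functions are deterministic, with Euclidean norm at most $C\log K$. Lemma \ref{L:apriori} gives $\cR_t(I)\prec1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:SA}]
Take the coupling of Proposition \ref{P:noise}, and let $G$ solve \eqref{E:G}. Subtracting \eqref{E:G} from \eqref{E:Duh2},
\begin{multline*}
Z_t-G_t=\cX_t-\cG_t+K^{-1/2}\cR_t+\int_0^tU_{u,t}A_u[g_u-D_u\cJ Z_u]\bar S_u\,du\\
+\int_0^tU_{u,t}A_u[D_u(\cJ Z_u-G_u)]\nu_u\,du .
\end{multline*}
W.h.p.\ $\sup_u\|Z_u\|\le\ell^3$, so the retraction is inactive. By (K2) and \eqref{E:J}, then, $\sup_u\|g_u-D_u\cJ Z_u\|_\infty\lesssim K^{-1/2}$ w.h.p. With Proposition \ref{P:noise} and Lemma \ref{L:bil} we obtain, w.h.p.\ for all $t$,
\[
\|Z_t-G_t\|\le C\ell^cK^{-1/2}+C\int_0^t\|Z_u-G_u\|\,du .
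\]
Gronwall's inequality proves the theorem for the modified rates. Gluing in the coupling of Lemma \ref{L:true} proves it for the original ones.
\end{proof}

\subsection{Proof of Proposition \ref{P:opt}}

(a) This is a form of the classical lower bound in \cite{KMT}. Let $K$ founders of one type and age zero die at rate one without offspring. Over a time $\epsilon K^{-1}\log K$, the process $\sqrt K(1,Z_t)=(1,S_t)-Ke^{-t}$ increases by at most $\epsilon\log K$. On the other hand, $(1,G_t)$ is a Brownian bridge evaluated at $1-e^{-t}$. By L\'evy's modulus of continuity, with probability tending to one, $\sqrt K(1,G)$ increases by at least $\sqrt{\epsilon e^{-T}}\log K$ over some such time interval. Take $\epsilon=e^{-T}/4$.

(b) Start with $K$ founders of each of two types, and let everybody die at rate one. An individual of type 2 leaves $0$ or $2$ children of type 2, with equal probabilities. An individual of type 1 leaves $0$ or $2$ children of type 1, with probability
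\[
g_\mu=\min\big(|\mu(\text{type }2)-1|^a,1/2\big)
\]
each, and otherwise one. The parameters $q$ are constant, and both types have mass one under $\nu_t$. Since $g_{\nu_t}=0$, \eqref{E:var} gives $G_T(\text{type }1)=0$.

The type 2 population is autonomous, and $Z(\text{type }2)$ converges to a Brownian motion $B$. Given that population, the number of individuals of type 1 is a martingale with unit jumps and predictable quadratic variation $2\int_0^Tg_{\bar S_u}S_u(\text{type }1)\,du$. By the martingale central limit theorem, $K^{a/4}Z_T(\text{type }1)$ converges in law to a centred normal mixture with variance $2\int_0^T|B_u|^adu>0$. \qed

\section{Appendices for Section \ref{S:Gauss}}\label{A:B}

\subsection{Proof of Theorem \ref{T:Stein}}

All constants here are absolute. Let $g$ be a standard Gaussian vector, independent of everything else. For $0\le t\le1$ put
\[
\sigma=2\kappa\sqrt p,\qquad C_t=t\Sigma+\sigma^2I,\qquad c=\sqrt{1-t},\qquad Y_t=cX+C_t^{1/2}g .
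\]
With $t_*=\max(t,1/\|\Sigma_+\|)$ we have
\[
C_t\succeq t_*\Sigma_+,\qquad\int_0^1dt/t_*\le p .
\]
Write $\tilde b=C_t^{-1/2}b$. Let $Q_{-1}=0$, $O_k=Q_k-Q_{k-1}$ and $P_k=I-Q_{k-1}$. At most $p$ of the projections $O_k$ are non-zero, and $|\widetilde{P_kb}|\le(t_*2^k)^{-1/2}|b|$. We show that the law of $Y_t$ moves with a velocity that is small in the maximum norm.

\subsubsection{The derivative along the interpolation}

Let $F$ be bounded and $1$-Lipschitz for $|\cdot|_\infty$, so that $\sum_l|\partial_lF|\le1$ almost everywhere. Put $\bar F(x)=\E F(x+C_t^{1/2}g)$. Then $\|\nabla^2\bar F\|\le1/\sigma\le1$. With $x=cX$, for $t<1$,
\[
2\frac{d}{dt}\E F(Y_t)=\E\big[\tr(\Sigma\nabla^2\bar F(x))-c^{-1}X\cdot\nabla\bar F(x)\big].
\]
By hypothesis, $\E[a_j\cdot\nabla\bar F(x-ca_j-c\eta_j)]=0$. Subtract these terms and apply Taylor's formula. With $R=\sum_ja_j^{\otimes2}-\Sigma$, the right side becomes $\E[-T_1+T_2-T_3]$, where
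\begin{align*}
T_1&=\tr(R\nabla^2\bar F(x)),\\
T_2&=c\sum_j\int_0^1(1-\theta)\nabla^3\bar F(x-\theta ca_j)[a_j,a_j,a_j]\,d\theta,\\
T_3&=\sum_j\int_0^1\nabla^2\bar F(x-ca_j-\theta c\eta_j)[\eta_j,a_j]\,d\theta .
\end{align*}
Undoing the Taylor expansion shows that $|T_2-T_1|\le\tr\Sigma+\sum_j|a_j|^2$. The $j$th term of $T_3$ is at most $|a_j||\eta_j|$ in absolute value. So, at a total cost of $\mathcal E$, we may restrict to $\Omega_0$, replace $\eta_j$ by $\eta_j'$, and then condition $T_3$ on $\cH$.

We claim that there is a random vector $V_t$, a function of $\cH$ and $g$ that does not depend on $F$, such that
\begin{equation}\label{E:vel}
\frac{d}{dt}\E F(Y_t)\le\E[\nabla F(Y_t)\cdot V_t]+\mathcal E,\qquad\big\||V_t|_\infty\big\|_p\le C\kappa^3p^2/t_* .
\end{equation}
Since $m^{1/p}\le e$, it suffices to bound each coordinate of $V_t$ in $L^p$. We do this given $\cH$, on $\Omega_0$.

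\subsubsection{Bounds on the velocity}

Let $I_n(f)$ be the element of the $n$th Wiener chaos of $g$ with kernel $f$, normalised so that $e^{b\cdot g-|b|^2/2}=\sum_nI_n(b^{\otimes n})/n!$. Differentiating the Cameron--Martin formula gives
\begin{multline}\label{E:CM}
\nabla^{n+1}\bar F(x+h)[b_0,b_1,\dots,b_n]\\
=\E_g\Big[b_0\cdot\nabla F(x+C_t^{1/2}g)\sum_{r\ge0}\frac1{r!}I_{n+r}\big(\tilde b_1\otimes\dots\otimes\tilde b_n\otimes\tilde h^{\otimes r}\big)\Big].
\end{multline}
Hypercontractivity \cite[Theorem 5.10]{Jan} gives $\|I_n(f)\|_p\le p^{n/2}\sqrt{n!}\,|f|$. Consequently, for $n\le2$ and $b>0$,
\begin{equation}\label{E:hyp}
|f_r|\le b(1+r)p^{-r/2}\ \text{ for all }r\quad\Longrightarrow\quad\Big\|\sum_r\frac{I_{n+r}(f_r)}{r!}\Big\|_p\le Cbp^{n/2}.
\end{equation}
All the shifts $h$ in $T_2$ and $T_3$ now satisfy $|\tilde h|\le2\kappa/\sigma=p^{-1/2}$. Finally, let $P$ be a spectral projection of $\Sigma$, and let $B_j$ be tensors of a common order. The Gram matrix of the vectors $\widetilde{Pa_j}$ has norm at most $\kappa^2/t_*$ by (G1), so
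\begin{equation}\label{E:Gram}
\Big|\sum_j\widetilde{Pa_j}\otimes B_j\Big|\le\kappa t_*^{-1/2}\Big(\sum_j|B_j|^2\Big)^{1/2}.
\end{equation}

\emph{The term $T_1$.} We have
\[
R=\sum_k(Q_kRQ_k-Q_{k-1}RQ_{k-1})=\sum_k(O_kRQ_k+Q_{k-1}RO_k).
\]
By symmetry of the Hessian and Gaussian integration by parts, $T_1$ contributes the vector $\sum_k(Q_k+Q_{k-1})RO_kC_t^{-1/2}g$. By (G1), each matrix in this sum has norm at most $2\kappa t_*^{-1/2}$. So each coordinate has $L^p$ norm at most $C\kappa p^{3/2}t_*^{-1/2}$.

\emph{The term $T_2$.} Telescope
\[
a_j^{\otimes3}=\sum_k\big((P_ka_j)^{\otimes3}-(P_{k+1}a_j)^{\otimes3}\big).
\]
By symmetry, $T_2$ splits into at most $3p$ sums over $j$, with directions $[O_ka_j,P'a_j,P''a_j]$, where $P',P''\in\{P_k,P_{k+1}\}$. Apply \eqref{E:CM} with $b_0=O_ka_j$ and $h_j=-\theta ca_j$. For coordinate $l$, the kernel of order $2+r$ is
\[
f_r=\sum_j\widetilde{P'a_j}\otimes\Big((O_ka_j)_l\,\widetilde{P''a_j}\otimes\tilde h_j^{\otimes r}\Big).
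\]
By (G1),
\[
\sum_j(O_ka_j)_l^2\le\kappa^22^{k+1},\qquad|\widetilde{P''a_j}|^2\le\kappa^2/(t_*2^k).
\]
The powers of two cancel, and \eqref{E:Gram} gives $|f_r|\le2\kappa^3p^{-r/2}/t_*$. By \eqref{E:hyp}, the total contribution of $T_2$ to a coordinate has $L^p$ norm at most $C\kappa^3p^2/t_*$.

\emph{The term $T_3$.} Apply \eqref{E:CM} with $b_0=\eta_j'$, $b_1=a_j$ and $h_j=-c(a_j+\theta\eta_j')$. For coordinate $l$, the kernel of order $1+r$ is
\[
f_r=\sum_j\tilde a_j\otimes B_j,\qquad B_j=\E\big[(\eta_j')_l\,\tilde h_j^{\otimes r}\mid\cH\big].
\]
Write $\tilde h_j^{\otimes r}$ as the $\cH$-measurable tensor $(-c\tilde a_j)^{\otimes r}$ plus $r$ further tensors. Each of the latter has one factor $-c\theta\tilde\eta_j'$, and $r-1$ factors of norm at most $p^{-1/2}$. For any random tensor $\Psi$ with $|\Psi|\le1$, duality and (G2) give
\[
\big|\E[\tilde\eta_j'\otimes\Psi\mid\cH]\big|\le\sup_{\|\sT\|_{HS}\le1}\E\big[|\sT\tilde\eta_j'|\,\big|\,\cH\big]\le\kappa(Nt_*)^{-1/2}.
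\]
Using the first part of (G2) for the remaining tensor, we find
\[
|B_j|\le\kappa N^{-1/2}p^{-r/2}\big(1+r\kappa\sqrt{p/t_*}\big).
\]
By \eqref{E:Gram}, $|f_r|\le\kappa^3\sqrt p\,(1+r)p^{-r/2}/t_*$. By \eqref{E:hyp}, the contribution of $T_3$ has $L^p$ norm at most $C\kappa^3p/t_*$. This proves \eqref{E:vel}.

\subsubsection{Construction of the coupling}

Let $\bar V_t=C\kappa^3p^2/t_*$, with $C\ge1$ so large that $\||V_t|_\infty\|_p\le\bar V_t/e$. Then $\E(|V_t|_\infty-\bar V_t)^+\le e^{-p}\bar V_t$. Put $\Delta_t=\int_0^t\bar V_{t'}dt'$, so that $1\le\Delta_1\le C\kappa^3p^3$.

Let $B\subset\R^m$ be closed and non-empty, and let $d$ be the distance to $B$ in the maximum norm. Take a smooth $\phi$ with $0\le\phi'\le1$, $\phi=0$ on $(-\infty,0]$ and $\phi=1$ on $[2,\infty)$. Put $F^t=\phi((d-\Delta_t)/\Delta_1)$. Writing $\phi'$ for the derivative at the same argument, we have $\sum_l|\partial_lF^t|\le\phi'/\Delta_1$ and $\partial_tF^t=-\bar V_t\phi'/\Delta_1$. By \eqref{E:vel},
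\[
\frac d{dt}\E F^t(Y_t)\le\Delta_1^{-1}\E(|V_t|_\infty-\bar V_t)^++\mathcal E .
\]
Integrating over $[0,1]$, we obtain
\[
\P(Y_0\in B)\le\P\big(d(Y_1)\le3\Delta_1\big)+e^{-p}+\mathcal E .
\]
Since this holds for every closed $B$, Strassen's theorem \cite{Str} gives a coupling with $\P(|Y_0-Y_1|_\infty>3\Delta_1)\le e^{-p}+\mathcal E$. Finally, $Y_0$ and $Y_1$ are distributed as $X+\sigma g$ and $Y+\sigma g$, and $\P(|g|_\infty>2\sqrt p)\le e^{-p}$. Gluing the three couplings proves the theorem. \qed

\subsection{Proof of Corollary \ref{C:emp}}

By the copula representation we may assume that $F$ has uniform marginals on $[0,1]$. Choose $k_0$ with $n\le2^{k_0}<2n$, and list the dyadic boxes whose sides are at least $2^{-k_0}$. Each point lies in $(k_0+1)^d$ of them.

Let $a_j$ be the centred vector of their indicators at the $j$th observation, divided by $2(k_0+1)^{d/2}$, so that $|a_j|\le1$. Take $\eta_j=0$, $\Sigma=\operatorname{Cov}(X)$, and $p$ a large multiple of $\log n$. By (T2), (G1) holds with $\kappa=Cp$ outside an event of probability $e^{-p}$. Theorem \ref{T:Stein} therefore couples all the centred box counts to their Gaussian analogues within $Cp^6k_0^{d/2}$.

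An orthant with its vertex on the grid is a disjoint union of at most $(k_0+1)^d$ boxes. Any other orthant differs from such a one within $d$ slabs, each of probability at most $1/n$. The resulting error in the counts is $O(\log n)$, outside an event of probability $n^{-a}$. This follows from Bernstein's inequality for the sample, and from Dudley's bound and Gaussian concentration for $\sqrt nB$. \qed

\begin{thebibliography}{99}

\bibitem{BL} A. D. Barbour and M. J. Luczak, Central limit approximations for Markov population processes with countably many types, \emph{Electron. J. Probab.} 17 (2012), no. 90.

\bibitem{Bon} T. Bonis, Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem, \emph{Probab. Theory Related Fields} 178 (2020), 827--860.

\bibitem{BS} S. Bourguin and K. Spiliopoulos, Uniform-in-time quantitative fluctuations of large scale interacting particle systems, arXiv:2605.03057.

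\bibitem{Bur} D. L. Burkholder, Explorations in martingale theory and its applications, \emph{Lecture Notes in Math.} 1464, Springer, 1991, 1--66.

\bibitem{CY} M. D. Cattaneo and R. R. Yu, Strong approximations for empirical processes indexed by Lipschitz functions, arXiv:2406.04191.

\bibitem{Cha} S. Chatterjee, A new approach to strong embeddings, \emph{Probab. Theory Related Fields} 152 (2012), 231--264.

\bibitem{CR} L. H. Y. Chen and A. R\"ollin, Stein couplings for normal approximation, arXiv:1003.6039.

\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FHJK1} J. Y. Fan, K. Hamza, P. Jagers and F. C. Klebaner, Convergence of the age structure of general schemes of population processes, \emph{Bernoulli} 26 (2020), 893--926.

\bibitem{FHJK} J. Y. Fan, K. Hamza, P. Jagers and F. C. Klebaner, Limit theorems for multi-type general branching processes with population dependence, \emph{Adv. Appl. Probab.} 52 (2020), 1127--1163. Statements are quoted from the March 2019 version, arXiv:1903.04747.

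\bibitem{FSWW} X. Fang, Z.-Y. Su, J. Wang and X. Wang, Sharp fourth-moment Wasserstein CLT bounds, arXiv:2610.35354.

\bibitem{FT} R. Ferri\`ere and V. C. Tran, Stochastic and deterministic models for age-structured populations with genetically variable traits, arXiv:0809.3767.

\bibitem{Jan} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{KMT} J. Koml\'os, P. Major and G. Tusn\'ady, An approximation of partial sums of independent RV's, and the sample DF. I, \emph{Z. Wahrsch. Verw. Gebiete} 32 (1975), 111--131.

\bibitem{Kur} T. G. Kurtz, Strong approximation theorems for density dependent Markov chains, \emph{Stochastic Process. Appl.} 6 (1978), 223--240.

\bibitem{Oel} K. Oelschl\"ager, Limit theorems for age-structured populations, \emph{Ann. Probab.} 18 (1990), 290--318.

\bibitem{Pro} A. Prodhomme, Strong Gaussian approximation of metastable density-dependent Markov chains on large time scales, arXiv:2010.06861.

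\bibitem{Rio} E. Rio, Local invariance principles and their application to density estimation, \emph{Probab. Theory Related Fields} 98 (1994), 21--45.

\bibitem{Str} V. Strassen, The existence of probability measures with given marginals, \emph{Ann. Math. Statist.} 36 (1965), 423--439.

\bibitem{Tro} J. A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012), 389--434.

\bibitem{Tus} G. Tusn\'ady, A remark on the approximation of the sample DF in the multidimensional case, \emph{Period. Math. Hungar.} 8 (1977), 53--55.

\bibitem{Zhai} A. Zhai, A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate, \emph{Probab. Theory Related Fields} 170 (2018), 821--845.

\end{thebibliography}

\end{document}
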